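# Correlation amplitude and entanglement entropy in XX chains with arbitrary bond disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using exact free-fermion inequalities and random-walk methods, we study the mean longitudinal ground-state correlation function $C(l)$ of the XX spin-1/2 chain with independent, identically distributed couplings. We prove that $-l^2C(l)$ lies between two absolute positive constants for every coupling distribution and every odd $l$. The exponent $\eta=2$ is thus universal without exception. The amplitude is not. If the logarithm of the ratio of two couplings is attracted to a stable law of index $\alpha$, we prove that $-l^2C(l)\to\Gamma(1+\alpha)^4/[8\,\Gamma(1+2\alpha)\Gamma(1+\alpha/2)^4]$. This equals the conjectured value $1/12$ only at $\alpha=2$, and rises to $1/8$ as $\alpha\to0$. The same amplitude fixes the slope of the structure factor and the effective central charge, which exceeds that of the clean chain at small $\alpha$. No renormalization-group approximation is made.

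## I. INTRODUCTION

Quenched disorder reorganizes the ground state of a quantum spin chain at all large length scales [1]. The simplest example is the random XX chain,

$$H=\sum_iJ_i\left(S_i^xS_{i+1}^x+S_i^yS_{i+1}^y\right),\tag{1.1}$$

with independent couplings $J_i>0$ drawn from a distribution $P_0$. We consider the disorder average $C(l)=\overline{\langle S_0^zS_l^z\rangle}$ in the ground state of the infinite chain. It vanishes for even $l\neq0$. In the clean chain it equals $-1/(\pi l)^2$ for odd $l$ [2].

With disorder, the strong-disorder renormalization group (SDRG) [3] describes the ground state as a collection of singlets of all lengths. From it Fisher obtained the decay exponent $\eta=2$ [4], and Refael and Moore obtained the block entropy $(c_{\rm eff}/3)\ln l$ with $c_{\rm eff}=\ln2$ [5].

Hoyos, Vieira, Laflorencie, and Miranda [6] then proposed that the odd and even correlation amplitudes of random XXZ chains obey $\upsilon_{\rm o}+\upsilon_{\rm e}=-1/4$ along a symmetry axis, independently of the disorder. For Eq. (1.1) this means

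$$C(l)\simeq-\frac1{12\,l^2}\qquad(l\text{ odd}).\tag{1.2}$$

Their evidence came from the SDRG, a toy model, and numerics. Later exact diagonalization supports Eq. (1.2) [7], and corrections to the singlet-length distribution have been studied in Ref. [8].

These results concern distributions that are not too broad. When $\ln J$ has a power-law tail, Karevski *et al.* found a line of other fixed points in the related Ising chain [9]. Juhász found nonuniversal singlet amplitudes for long-range hopping [10]. Rigorous work has addressed the low-energy spectrum and transport [11–13]. We know of no published proof of Eq. (1.2), and of no calculation of the amplitude for broad disorder.

Here we prove two statements about the exact ground state.

**(i)** *There are absolute constants $0<K_1<K_2<\infty$ such that, for every distribution $P_0$ on $(0,\infty)$ and every odd $l$,*

$$K_1\le-l^2C(l)\le K_2.\tag{1.3}$$

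No moment or regularity condition is needed. The bounds hold uniformly through the crossover from the clean chain, and they exclude multiplicative logarithms in $C(l)$.

**(ii)** *Suppose that $\ln(J_1/J_0)$ is in the domain of attraction of a symmetric stable law of index $\alpha\in(0,2]$. Then, along odd $l$,*

$$\lim_{l\to\infty}\left[-l^2C(l)\right]=A(\alpha)\equiv\frac{\Gamma(1+\alpha)^4}{8\,\Gamma(1+2\alpha)\,\Gamma(1+\alpha/2)^4}.\tag{1.4}$$

The case $\alpha=2$ contains every nonconstant distribution with finite ${\rm Var}\ln J$, including the box, power-law, and binary ones of Ref. [6]. Since $A(2)=1/12$, it gives Eq. (1.2) at any disorder strength. An example with $\alpha<2$ is $P_0(J)=\alpha J^{-1}(1-\ln J)^{-1-\alpha}$ on $(0,1]$. There the sum rule of Ref. [6] fails and is replaced by $\upsilon_{\rm o}+\upsilon_{\rm e}=-3A(\alpha)$.

We derive Eq. (1.3) in Sec. II and Eq. (1.4) in Sec. III. Sections IV and V treat the entanglement entropy and the structure factor, and Sec. VI concludes. Two steps of Sec. III are carried out in the appendices. Throughout, $K$ denotes absolute positive constants that may change from line to line.

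## II. MEAN CORRELATION FUNCTION FOR ARBITRARY DISORDER

### A. Free fermions and the random walk

For an open chain with an even number of sites, the Jordan-Wigner transformation gives [2]

$$\langle S_i^zS_j^z\rangle=-\tfrac14T_{ij}^2\quad(i\ne j),\qquad T={\rm sgn}\,h,\tag{2.1}$$

where $h$ is the symmetric tridiagonal matrix with $h_{i,i+1}=J_i$ and zero diagonal. Rescaling all couplings leaves $T$ unchanged, so we take the median of $J$ to be 1.

As in Ref. [14], we encode the couplings in the heights of a walk. With $V_0=0$, set

$$V_{i+1}-V_i=-(-1)^i\ln J_i,\qquad u_i=e^{-2(-1)^iV_i}.\tag{2.2}$$

For a set of sites $I$, let $U_I$ and $W_I$ be the sums of $u_i$ over its even and odd sites, respectively.

We use three symmetries of the disorder measure. A shift by one site turns the walk upside down. So does the reflection $i\to l-i$ with $l$ odd. Reversing a block with an even number of bonds reverses its height profile.

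The infinite chain is well defined. Almost surely $\sum1/J_i$ diverges in both directions, so $h$ is essentially self-adjoint by Carleman's criterion. Its zero modes have moduli $\sqrt{u_i}$ on one sublattice. They are not normalizable, because a symmetric walk does not tend to $\pm\infty$. Hence $T$ converges strongly as the ends recede.

Let $Z_I(\omega)=\det(\omega+{\rm i}h_I)$ for the isolated interval $I$. This is a monomer-dimer partition function, with weights $\omega$ for monomers and $J_i^2$ for dimers [15]. For odd $j-i>0$, Cramer's rule gives

$$\left[\frac h{h^2+\omega^2}\right]_{ij}=\sin\frac{\pi(j-i)}2\,g_{ij},\qquad g_{ij}=J_i\cdots J_{j-1}\frac{Z_{<i}Z_{>j}}{Z},\qquad|T_{ij}|=\frac2\pi\int_0^\infty g_{ij}\,d\omega.\tag{2.3}$$

Now sum out the sites outside $[0,l]$, and multiply the numerator and denominator of $g_{0l}$ by $u_0u_1\cdots u_l$. Since $u_iu_{i+1}J_i^2=1$, dimers acquire unit weight, and

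$$g_{0l}=\frac{\sqrt{u_0u_l}}{D},\qquad D=1+\sum_{p\ge1}\omega^{2p}\sum_{0\le i_1<j_1<\dots<i_p<j_p\le l}\ \prod_{k=1}^p\tilde u_{i_k}\tilde u_{j_k}.\tag{2.4}$$

Here the $i_k$ are even and the $j_k$ odd. The weights are $\tilde u_0=u_0+R_-$, $\tilde u_l=u_l+R_+$, and $\tilde u_i=u_i$ otherwise, with

$$R_-=\cfrac1{\omega^2u_{-1}+\cfrac1{u_{-2}+\cfrac1{\omega^2u_{-3}+\cdots}}}\tag{2.5}$$

and $R_+$ built in the same way from $u_{l+1},u_{l+2},\dots$.

For $I=[-k,-1]$ we have estimates familiar from the theory of strings [16],

$$\frac{U_I}{1+\omega^2U_IW_I}\le R_-\le U_I+\frac1{\omega^2W_I}.\tag{2.6}$$

To prove them, start from the fact that the tail of the fraction lies in $[0,\infty]$. Then add one site at a time, using $x+y/(1+cy)\ge(x+y)/[1+c(x+y)]$. The same bounds hold for $R_+$ with $U$ and $W$ exchanged.

Let $Y=\sum u_ju_i$ over odd $j$ and even $i$ with $0<j<i<l$. Grouping the indices in Eq. (2.4) into pairs $(j_k,i_{k+1})$ gives, for $\omega^2Y<1$,

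$$D\le1+\frac{\omega^2(R_-+U_{[0,l]})(R_++W_{[0,l]})}{1-\omega^2Y}.\tag{2.7}$$

Finally, define the monomer probability and the mean monomer number,

$$m_i=\left[\frac{\omega^2}{\omega^2+h^2}\right]_{ii},\qquad M_I={\rm Tr}\,\frac{\omega^2}{\omega^2+h_I^2}=\omega\partial_\omega\ln Z_I.\tag{2.8}$$

Both increase with $\omega$. Cutting a bond changes the eigenvalue counting function by at most 1, and therefore changes $M$ by at most 2.

We have $m_0=u_0/(u_0+R_-+R')$, where $R'$ is the fraction built from $u_1,u_2,\dots$. Thus $m_0$ can only increase if the chain is made to end at an even site. Moreover, Eq. (2.6) gives, for any interval $I\ni0$,

$$m_0\le u_0/U_I+\omega^2u_0W_I.\tag{2.9}$$

### B. Upper bound

We prove a bound for blocks, which is needed in Sec. IV. Let $\mathcal A$ and $\mathcal B$ be finite sets with $\ell=\min\mathcal B-\max\mathcal A\ge30$. Put $k=\lfloor\ell/6\rfloor$ and $I=[\max\mathcal A+2k,\min\mathcal B-2k]$. Define the random frequency $\omega_*$ by $M_I(\omega_*)=10$.

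Take $i\in\mathcal A$ and $j\in\mathcal B$ of opposite parity. Four cuts separate $I$ and the two outer pieces from the rest of the chain. Equation (2.3) therefore gives

$$\omega\partial_\omega\ln g_{ij}\le8-M_I\le-2\qquad(\omega\ge\omega_*).$$

Up to a sign, $\omega^2\partial_\omega g_{ij}$ is a matrix element of $2\omega^3h/(\omega^2+h^2)^2$. The modulus of this operator is at most $\omega^2/(\omega^2+h^2)$. Applying the Schwarz inequality at $\omega_*$ and then integrating the differential inequality, we find

$$g_{ij}(\omega)\le\frac{\omega_*}{2\omega^2}\sqrt{m_i(\omega_*)m_j(\omega_*)}\qquad(\omega\ge\omega_*).\tag{2.10}$$

For the low frequencies, integrate by parts:

$$\frac\pi2T=\int_0^{\omega_*}\frac{2\omega^2h\,d\omega}{(\omega^2+h^2)^2}+\frac{\omega_*h}{\omega_*^2+h^2}+\int_{\omega_*}^\infty\frac{h\,d\omega}{\omega^2+h^2}.$$

The first term has modulus at most $\pi\omega_*^2/(\omega_*^2+h^2)$. The $\mathcal A\times\mathcal B$ block of $h/(\omega^2+h^2)$ has rank at most two, so its trace norm $\|\cdot\|_1$ is at most $\sqrt2$ times its Hilbert-Schmidt norm. Since $2(\pi+\sqrt2)/\pi<3$, every sample obeys

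$$\|T_{\mathcal{AB}}\|_1^2\le9\sum_{i\in\mathcal A}m_i(\omega_*)\sum_{j\in\mathcal B}m_j(\omega_*).\tag{2.11}$$

To average this, let $n(\omega)=\lim_{N\to\infty}\overline{M_{[1,N]}}/N$. The cutting bound shows that the limit exists and that $|\overline{M_{[1,N]}}-nN|\le2$. Hence $n$ increases continuously from 0 to 1.

Replace each $m_i$ by its larger value $\hat m_i$ in the chain $[i-2k,i+2k]$. In turn, $\hat m_0$ is bounded by the value of $m_0$ in each chain $[-2p,2k-2p]$ with $0\le p\le k$. Averaging over $p$ and using translation invariance,

$$\overline{\hat m_i(\omega)}\le\frac{\overline{M_{[0,2k]}}}{k+1}\le2n(\omega)+\frac{12}\ell.\tag{2.12}$$

It remains to control $n(\omega_*)$. At fixed $\omega$, cut the chain from left to right each time the current piece reaches $M\ge14$. The pieces have independent, identically distributed lengths $\tau$, and each has $M<17$. The renewal theorem gives $n\le19/\overline\tau$.

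By Markov's inequality, an interval of $\lceil38/n\rceil$ sites contains a subinterval with $M\ge14$ with probability at least $1/2$. One such subinterval inside $I$ forces $M_I\ge10$. Therefore

$${\rm Prob}\left[\,|I|\,n(\omega_*)>t\,\right]\le2^{-\lfloor t/39\rfloor}.\tag{2.13}$$

The frequency $\omega_*$, the functions $\hat m_i$ on $\mathcal A$, and the functions $\hat m_j$ on $\mathcal B$ depend on three disjoint sets of bonds. Combine Eqs. (2.11)–(2.13) with the Schwarz inequality. For any event $G$ determined by the bonds of $I$,

$$\overline{\|T_{\mathcal{AB}}\|_1^2\,\mathbf 1_G}\le K\,\frac{|\mathcal A||\mathcal B|}{\ell^2}\sqrt{{\rm Prob}\,G}.\tag{2.14}$$

For the sure event this also holds trivially when $1\le\ell<30$, since $\|T\|=1$. Taking single sites gives the upper bound in Eq. (1.3).

### C. Lower bound

Let $U=U_{[-j,l]}$ and $W=W_{[0,l+j]}$. Suppose that

$$W\le\lambda W_{[-j,-1]},\qquad U\le\lambda U_{[l+1,l+j]}.\tag{2.15}$$

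Since $Y\le UW$, Eqs. (2.6) and (2.7) bound $D$ by a function of $\lambda$ alone when $1/4\le\omega\sqrt{UW}\le1/2$. Thus

$$T_{0l}^2\ge c(\lambda)\,\frac{u_0u_l}{UW},\qquad c(\lambda)>0.\tag{2.16}$$

We now construct walks that obey Eq. (2.15), with probability bounded below independently of $P_0$.

Assume first that $l\ge1008$. Let $N$ be the largest even integer with $6b\le l$, where $b=56(N+1)$. Let $d$ be a median of the oscillation, $\max V-\min V$, over $N$ bonds.

Call a stretch *flat* if its oscillation is at most $4d$. A stretch of at most $pN$ bonds is flat with probability at least $4^{-p}$. Indeed, it suffices that each successive block of $N$ bonds have oscillation at most $d$ and a net increment that is zero or directed toward the initial height. By block reversal, this has probability at least $1/4$ per block.

Call a block of $b$ bonds an *ascending ramp* if it rises by at least $24d$ and contains no drop larger than $4d$. A descending ramp is its reverse.

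Ramps have probability at least $1/K$. This is clear if $d=0$. Otherwise, the walk moves by $d/2$ within $N$ bonds with probability at least $1/2$. From one of the two sublattices, the first such move is upward with probability at least $1/4$. From the other, we first require one nonnegative step. So with probability at least $1/8$ the walk gains $d/2$ within $N+1$ bonds, ending at its running maximum with no drop larger than $d$. Repeat this 56 times and complete the block with a flat stretch.

Let $\mu\ge24d$ be a conditional median of the height of a ramp. The following pattern of six blocks of $b$ bonds then has probability at least $1/K$:

- Block 1 is flat.
- Blocks 2–4 are descending ramps of height at least $\mu$.
- Block 5 is flat. We call its initial height $v$.
- Block 6 is an ascending ramp of height at most $\mu$.

Let $\mathcal J$ be the set of even sites in blocks 4–6 with height at most $v+4d$. It includes all even sites of block 5, and none of its sites is below $v-8d$. Hence

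$$\tfrac12b\,e^{-2v-8d}\le U_{\mathcal J}\le2b\,e^{-2v+16d}.\tag{2.17}$$

Fix an even $j\in[3b,6b]$. Require that the pattern occur starting at site $-j$, with $0\in\mathcal J$. Require also the mirror event under $i\to l-i$, whose quantities we denote by $v'$ and $\mathcal J'$. Finally, require the stretch between the two patterns to be flat. These three events are independent, and together they imply

$$v+36d\le v'\le v+2\mu+12d.$$

Every even site of $[-j,l]$ outside $\mathcal J$ has height at least $v+4d$. For the part of the mirrored block 4 that precedes $l$, this uses $V_l\ge v'-4d$ and the ramp property. Hence $U\le KU_{\mathcal J}$, and by symmetry $W\le KW_{\mathcal J'}$.

Block 1 lies at heights at least $v+3\mu-4d\ge v'+8d$. The mirror image of Eq. (2.17) then gives $W_{\mathcal J'}\le4W_{[-j,-1]}$. This and its mirror image establish Eq. (2.15) with an absolute $\lambda$.

Let $p_j$ be the average of $u_0/U_{\mathcal J}$ times the indicator of the first event. Equation (2.16) gives $\overline{T_{0l}^2}\ge p_j^2/K$. By translation invariance, $\sum_jp_j$ is exactly the probability of the pattern. Some $p_j$ is therefore at least $1/(Kl)$, which proves the lower bound for $l\ge1008$.

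For smaller $l$, let $q_-\le0\le q_+$ be the lower and upper quartiles of $-\ln J$. On $[0,l]$, require $-\ln J$ to lie alternately in $[0,q_+]$ and $[q_-,0]$. On $[-l,0]$ and $[l,2l]$, require it to lie alternately in $[q_+,\infty)$ and $(-\infty,q_-]$. This has probability at least $4^{-3l}$.

The walk then falls, rises, and falls monotonically, and each fall is at least as large as the rise. Equation (2.15) holds with $j=\lambda=l$, and $UW\le l^2u_0u_l$. This completes the proof of Eq. (1.3).

## III. CORRELATION AMPLITUDE

### A. Scaling limit

Under the hypothesis of (ii), there are constants $a_L=L^{1/\alpha+o(1)}$ such that $X_t^L=V_{\lfloor Lt\rfloor}/a_L$ converges in law to a two-sided symmetric $\alpha$-stable process $X$. The convergence is in the Skorokhod $J_1$ topology [17]. Quantities exponentially small in $a_L$ are negligible compared with any power of $L$.

We use the following standard almost sure properties of $X$ [18].

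(a) It is unbounded above and below in both time directions.

(b) It goes both above and below $X_t$ immediately after a jump time $t$, and both above and below $X_{t-}$ immediately before. Local extrema are therefore points of continuity.

(c) Local extrema are dense, and no two have the same height.

Call a local minimum $s$ and a local maximum $t>s$ a *singlet* if three conditions hold. Between them the path stays in the strip $[X_s,X_t]$. Followed leftward from $s$, it first leaves the strip through the top. Followed rightward from $t$, it first leaves through the bottom. This is the pairing of extrema produced by the SDRG [19], but we use it only as a definition.

By stationarity and scale invariance, the mean number of singlets with left end in $ds$ and length in $dr$ is

$$\rho\,r^{-2}\,ds\,dr\tag{3.1}$$

for some constant $\rho$. We show that $\rho$ is the correlation amplitude, and then compute it.

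### B. Reduction to a count of singlets

A physical singlet joins two clusters of spins, as emphasized in Ref. [6]. We represent these clusters by local weights.

Fix $\gamma>0$. For even $i$, let $I_i$ be the largest interval with $i\in I_i\subset[i-L,i+L]$ on which $V<V_i+\gamma a_L$. Set $w_i=u_i/U_{I_i}$. For odd $i$, use $-V$ and $W$ instead.

Let $\mathcal M$ be the set of local minima $s$ of $X$ such that, on each side, the excursion above $X_s$ has height greater than $\gamma$ or duration greater than 1. Define $\mathcal M'$ likewise for $-X$.

Call a path *generic* if it satisfies (a)–(c) and no excursion from a local extremum has height exactly $\gamma$ or duration exactly 1. Almost every path is generic, because a scale-invariant countable random set almost surely misses any given positive number.

Fix $r>2$ and put $L=l/r$. Appendix A shows that the law of $X^L$, weighted by $L^2w_0w_l/4$, converges weakly to a finite measure $Q_r$. With $\theta_sX=X_{s+\cdot}-X_s$, these measures satisfy

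$$\overline{\sum_{s\in\mathcal M\cap[0,1]}\ \sum_{t\in\mathcal M',\,t>s+2}\Phi(\theta_sX,t-s)}=\int_2^\infty dr\int\Phi(X,r)\,dQ_r\tag{3.2}$$

for all measurable $\Phi\ge0$. In particular, for almost every $r$, the measure $Q_r$ is carried by generic paths with $0\in\mathcal M$ and $r\in\mathcal M'$.

Appendix B shows that, along any sequence of samples converging to such a path,

$$\frac{T_{0l}^2}{w_0w_l}\to\begin{cases}1,&\text{if }(0,r)\text{ is a singlet},\\0,&\text{otherwise}.\end{cases}\tag{3.3}$$

To average this limit we need the bounds of Sec. II B, with $\mathcal A=\{0\}$ and $\mathcal B=\{l\}$. Put $\omega_L=e^{-2\gamma a_L}$ and $G=\{\omega_*>\omega_L\}$. Outside $G$, Eqs. (2.9) and (2.11) give

$$T_{0l}^2\le9w_0w_l+O(Le^{-2\gamma a_L}).$$

On $G$ we use Eq. (2.14). Applying weak convergence to the ratio (3.3) truncated at 9, we obtain

$$\limsup_{l\to\infty}\left|\tfrac14L^2\,\overline{T_{0l}^2}-Q_r(\text{singlet})\right|\le K\limsup_{l\to\infty}\sqrt{{\rm Prob}\,G}.\tag{3.4}$$

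The right side vanishes as $\gamma\to0$. To see this, take odd sites $j<j'$ and the vector $\chi$ with components $(-1)^{i/2}e^{-V_i}$ on the even sites between them. Then $h\chi$ has only two nonzero components, of moduli $e^{-V_j}$ and $e^{-V_{j'}}$. For a valley of depth at least $3\gamma a_L$ we have $\|h\chi\|=o(\omega_L)\|\chi\|$, so it contributes $1-o(1)$ to the trace $M_I(\omega_L)$. Eleven disjoint such valleys in $I$ exclude $G$. By (c), their limiting probability tends to 1 as $\gamma\to0$.

Every singlet of height greater than $\gamma$ has its ends in $\mathcal M$ and $\mathcal M'$. By Eqs. (3.1) and (3.2), $Q_r(\text{singlet})$ therefore increases to $\rho/r^2$ along $\gamma=1,\frac12,\frac13,\dots$, for almost every $r$. Choosing one $r$ outside the exceptional null sets, we conclude that

$$-l^2C(l)=\tfrac14r^2L^2\,\overline{T_{0l}^2}\to\rho.\tag{3.5}$$

### C. Calculation of the amplitude

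Following the idea of Ref. [5], we count the singlets that cross a given point per logarithmic scale. Related counts of extrema of stable processes appear in Ref. [20].

By Eq. (3.1), there are on average $\rho$ singlets with $s<0<t$ per unit of $\ln r$. There are equally many per unit of $\alpha\ln\xi$, where $\xi=X_t-X_s$ is the height. Indeed, if $\phi\ge0$ has unit integral, scale invariance gives

$$\overline{\sum\phi(\ln r)}=\int dy\,\overline{\sum\phi(\ln r)\phi(\alpha\ln\xi-y)}=\int dy\,\overline{\sum\phi(\ln r+y)\phi(\alpha\ln\xi)}=\overline{\sum\phi(\alpha\ln\xi)}.\tag{3.6}$$

Let $x_-(y)$ be the greatest depth reached to the left of the origin before the path first exceeds $y$. Let $y_+(x)$ be the greatest height reached to the right before it first drops below $-x$. These are independent step functions with the same law. A crossing singlet with $X_s=-x$ and $X_t=y$ exists precisely when

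$$x=x_-(y),\qquad y=y_+(x).$$

A symmetric stable process started at 0 leaves $[-x,y]$ through the top with probability [21]

$${\rm Prob}[x_-(y)\le x]=\int_0^{x/(x+y)}f(z)\,dz,\qquad f(z)=\frac{[z(1-z)]^{\alpha/2-1}}{B(\alpha/2,\alpha/2)}.\tag{3.7}$$

Put $\xi=x+y$ and $z=x/\xi$. The densities of $x_-(y)$ and $y_+(x)$ are then

$$p(x|y)=f(z)(1-z)/\xi,\qquad p(y|x)=f(z)z/\xi.$$

Sum a function $F(x,y)\ge0$ over the crossing singlets. Averaging over the right half of the path, for each of the countably many values of $x_-$, gives $\int dy\,F(x_-(y),y)\,p(y|x_-(y))$. Averaging next over the left half shows that the mean number of crossing singlets is

$$p(x|y)\,p(y|x)\,dx\,dy=f(z)^2z(1-z)\,dz\,\frac{d\xi}\xi.$$

Integrating over $z$ and using Eq. (3.6),

$$\rho=\frac{B(\alpha,\alpha)}{\alpha\,B(\alpha/2,\alpha/2)^2}=A(\alpha).\tag{3.8}$$

Together with Eq. (3.5), this proves Eq. (1.4).

### D. Discussion

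Three values are elementary:

$$A(2)=\frac1{12},\qquad A(1)=\frac1{\pi^2},\qquad A(0^+)=\frac18.$$

Cauchy disorder in $\ln J$ thus reproduces the clean amplitude.

The function $A$ is strictly decreasing. With $\psi$ the digamma function,

$$A'/A=4\psi(1+\alpha)-2\psi(1+2\alpha)-2\psi(1+\alpha/2).$$

This is negative because $\psi(1+x)$ is strictly convex in $\ln x$. The convexity follows from $x\psi'(1+x)=\int_0^\infty e^{-s}(s/x)(e^{s/x}-1)^{-1}ds$, which increases with $x$.

For general $P_0$, Eq. (1.3) cannot be strengthened to the existence of a limit. For couplings in $(0,1]$, $T_{0l}$ is continuous in the product topology, since the resolvent is continuous and $D\ge1+\omega^2u_0u_l$. At fixed $l$, $C(l)$ is therefore continuous in $P_0$ in total variation. Each class $\alpha$ is dense, because it depends only on the tail at $J\to0$. Baire's theorem then gives distributions for which every number in $[1/12,1/8]$ is a limit point of $-l^2C(l)$.

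## IV. ENTANGLEMENT ENTROPY AND ITS RELATION TO THE AMPLITUDE

For a product of singlets, the entropy is determined by the correlation function [6]. We now show that this relation holds to leading order in the exact ground state.

Let $\sigma\in[0,1]$ run over the singular values of the part of $T$ that joins a block of $l\ge2$ sites to its complement. Since $T^2=1$, the mean entropy is [22]

$$S(l)=\overline{\sum s(\sigma)},$$

where $s(\sigma)$ is the Shannon entropy of the probabilities $(1\pm\sqrt{1-\sigma^2})/2$. It obeys $\sigma^2/K\le s(\sigma)\le K\sigma$. By Eq. (2.1),

$$\overline{\sum\sigma^2}=8\sum_{k>0}\min(k,l)\,|C(k)|.\tag{4.1}$$

To bound $\overline{\sum\sigma}$, place a boundary of the block between sites 0 and 1. The entries $T_{ij}$ with $-l<i\le0<j$ and $2^p\le\max(|i|,j)<2^{p+1}$ fill two rectangles. By Eq. (2.14), each has mean trace norm at most $K\min(1,\sqrt{l/2^p})$. Summing over $p$ and both boundaries gives $\overline{\sum\sigma}\le K\ln l$. With Eqs. (1.3) and (4.1), we find for every $P_0$

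$$K^{-1}\ln l\le S(l)\le K\ln l.\tag{4.2}$$

Under the hypothesis of (ii), Eq. (4.1) is asymptotic to $4A(\alpha)\ln l$. We claim the same for the average of

$$\sum\sigma^4=\sum T_{ij}T_{i'j}T_{i'j'}T_{ij'},$$

where $i,i'$ are inside the block and $j,j'$ outside. The signs in Eq. (2.3) factorize, so every term is nonnegative.

Fix $\delta>0$ and keep only $i',j'$ within $\delta k$ of $i,j$, where $k=|j-i|\le l/2$ is odd. At each boundary, at least $(1-2\delta)k-2$ pairs $(i,j)$ have these neighborhoods on the proper sides.

On a singlet, Eq. (B1) shows that the sum over $i',j'$ is at least $[1-o(1)]w_iw_j$. Use Fatou's lemma for the weighted measures of Sec. III B, and then let $\gamma\to0$. The mean of that sum is at least $[4A(\alpha)-o(1)]/k^2$. Summing over $k$ and letting $\delta\to0$ proves the claim, since $\sigma^4\le\sigma^2$.

Finally, $s(\sigma)=o(\sigma)$ near 0 and $s(1)=\ln2$. For every $\epsilon>0$ there is thus a constant $K_\epsilon$ such that

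$$|s(\sigma)-\sigma^2\ln2|\le\epsilon\sigma+K_\epsilon(\sigma^2-\sigma^4).$$

It follows that

$$S(l)=\frac{c_{\rm eff}}3\ln l+o(\ln l),\qquad c_{\rm eff}=12A(\alpha)\ln2.\tag{4.3}$$

At $\alpha=2$ this is the Refael-Moore value. As $\alpha\to0$, $c_{\rm eff}$ tends to $\frac32\ln2\approx1.04$, above the clean value $c=1$. An increase of entanglement under disorder was previously predicted for chains with many states per site [23]. Equation (4.3) shows that it already occurs for spin 1/2.

## V. STRUCTURE FACTOR

We use the normalization of Ref. [6]. Since $T^2=1$ implies $\sum_lC(l)=0$,

$$\mathcal S^z(q)=2\pi\sum_le^{-{\rm i}ql}C(l)=4\pi\sum_{l>0}|C(l)|(1-\cos ql).\tag{5.1}$$

For $|q|\le\pi$, the sum of $(1-\cos ql)/l^2$ over positive odd $l$ is $\pi|q|/4$. Equation (1.3) therefore gives, for every $P_0$ and throughout the Brillouin zone,

$$\pi^2K_1|q|\le\mathcal S^z(q)\le\pi^2K_2|q|.\tag{5.2}$$

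Under the hypothesis of (ii), $\mathcal S^z(q)\simeq\kappa|q|$ as $q\to0$, with

$$\kappa=\pi^2A(\alpha)=\frac{\pi^2c_{\rm eff}}{12\ln2}.\tag{5.3}$$

The ratio $\kappa/c_{\rm eff}$ is the same in all stable classes.

## VI. CONCLUSIONS

For the XX chain with independent, identically distributed couplings, three features hold for every distribution, with absolute constants. They are the inverse-square decay of $C(l)$, the linear structure factor, and the logarithmic entropy. In a stable domain of attraction, all three coefficients are fixed by $A(\alpha)$. The amplitude $1/12$ of Ref. [6] is the Gaussian end point of this family.

We have not optimized $K_1$ and $K_2$ or obtained a rate of convergence in Eq. (1.4). The proofs rely on free fermions and concern the longitudinal component. They do not cover transverse correlations or the interacting XXZ chain.

## APPENDIX A: CONVERGENCE OF THE WEIGHTED MEASURES

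We first bound the total weight. Partition an interval of length $L$, from left to right, into maximal pieces with oscillation less than $\gamma a_L$. Each piece lies in $I_i$ for all its sites $i$, so its even weights sum to at most 1. For small $\delta$ and large $L$, each successive piece independently extends beyond $\delta L$ with probability at least $1/2$. The total weight therefore has a bounded second moment.

By Skorokhod's representation, we may now assume that $X^L\to X$ with $X$ generic. The set $\mathcal M$ is locally finite, since two of its points less than one time unit apart are separated by a rise of at least $\gamma$.

Suppose $i$ is even and $i/L\to s\notin\mathcal M$. Then $I_i$ contains an even site lower than $i$ by a positive multiple of $a_L$. At a jump this follows from (b), and otherwise from the definitions of $\mathcal M$ and of genericity. Hence $w_i$ is exponentially small in $a_L$. By compactness, this is uniform on compact sets disjoint from $\mathcal M$.

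Suppose instead that $s\in\mathcal M$. Let $\Delta$ be the set of sites within $\delta L$ of $sL$, with $\delta$ small. Then $\Delta\subset I_i$ for all $i\in\Delta$. All but a vanishing fraction of $U_\Delta$ comes from sites with $V_i/a_L$ close to $X_s$. For these sites, $I_i$ stops before either excursion ends. By (b) and (c), $I_i\setminus\Delta$ lies higher by a positive multiple of $a_L$. Thus

$$U_{I_i}/U_\Delta\to1,\tag{A1}$$

and the even weights in $\Delta$ sum to $1+o(1)$.

Let $\Phi$ be bounded and continuous. Let $\phi$ be continuous, compactly supported, and of unit integral. Stationarity, the two cases above, and the second-moment bound give

$$\frac L2\,\overline{w_0\Phi(X^L)}=\overline{\sum_{i\ {\rm even}}\phi(i/L)\,w_i\,\Phi(\theta_{i/L}X^L)}+o(1)\ \to\ \overline{\sum_{s\in\mathcal M}\phi(s)\Phi(\theta_sX)}\equiv\int\Phi\,dQ.\tag{A2}$$

Here $Q$ is the Palm measure of $\mathcal M$. Since $w_0$ depends only on the bonds in $[-L,L]$, the increments outside $[-1,1]$ under $Q$ are those of an independent stable process. Odd sites give the analogous measure $Q'$ for $\mathcal M'$.

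For $r>2$, the law weighted by $L^2w_0w_l/4$ factorizes between the two sides of $l/2$. Its limit $Q_r$ is obtained by joining, at time $r/2$, a $Q$ path centered at 0 to a $Q'$ path centered at $r$.

To obtain Eq. (3.2), restrict $s$ and $t$ to intervals more than two units apart. Cut the path midway between these intervals and apply the Palm identity in Eq. (A2) to each independent half. The position of the cut is immaterial, because the increments between the two unit windows are unweighted. Countably many such rectangles partition the region $t>s+2$.

## APPENDIX B: CORRELATION BETWEEN TWO CLUSTERS

Let $X^L\to X$, with $X$ generic, $0\in\mathcal M$, and $r\in\mathcal M'$. Put $U=U_{I_0}$ and $W=W_{I_l}$. By Eq. (A1), these sums are asymptotically carried by the sites within $\delta L$ of 0 and $l$, for every small $\delta$. Continuity of $X$ at 0 and $r$ then gives $w_0w_l=e^{-o(a_L)}$.

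Below, $\epsilon=e^{-ca_L}$, where $c>0$ is sufficiently small and depends on the path.

*The points do not form a singlet.* Set $z=\omega\sqrt{u_0u_l}$, so that $|T_{0l}|=(2/\pi)\int_0^\infty dz/D$. Up to reflection there are two cases.

In the first, the path goes below $X_0$ inside $(0,r)$. Some even $i\in(0,l)$ then has $u_i\ge u_0/\epsilon$, so $D\ge1+z^2/\epsilon$.

In the second, the path leaves the strip through the bottom on the left. By (b) and (c), its supremum up to that exit is strictly below $X_r$. Some interval $I=[-k,-1]$ therefore has $U_I\ge u_0/\epsilon$ and $W_I\le\epsilon u_l$. Equation (2.6) gives

$$D\ge1+z^2+\frac{z^2}{\epsilon(1+z^2)}.$$

In both cases $D\ge\max(1+z^2,\,2z/\sqrt\epsilon)$. Taking the geometric mean of these bounds yields $|T_{0l}|=O(\epsilon^{1/4})$. The ratio (3.3) tends to zero.

*The points form a singlet.* Now set $z=\omega\sqrt{UW}$. Choose continuity points $t_-<0$ and $t_+>r$ just beyond the exits from the strip, with $X_{t_-}>X_r$ and $X_{t_+}<X_0$.

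For small $\delta$, the point 0 is the unique minimum on $[t_-,r+\delta]$, and $r$ is the unique maximum on $[-\delta,t_+]$. The largest drop within $[-\delta,r+\delta]$ is then strictly smaller than $X_r-X_0$.

Apply Eqs. (2.4)–(2.7) to an even $i$ and an odd $j$ within $\delta L$ of 0 and $l$, with outer intervals reaching $t_\pm L$. Uniformly in $i$ and $j$,

$$R_-+U_{[i,j]}\le U\left[1+o(1)+\epsilon/z^2\right],\qquad R_++W_{[i,j]}\le W\left[1+o(1)+\epsilon/z^2\right],\qquad Y\le\epsilon UW.$$

Thus $D\le1+z^2+o(1)$ at fixed $z>0$. Fatou's lemma gives, with the same uniformity,

$$|T_{ij}|\ge[1-o(1)]\sqrt{\frac{u_iu_j}{UW}}.\tag{B1}$$

For the opposite inequality at $(i,j)=(0,l)$, keep in the sum of Eq. (2.4) only the $p=1$ terms with $i_1\le\delta L$ and $j_1\ge l-\delta L$. We have $W_{[-\delta L,\delta L]}\le\epsilon W$ and $U_{[l-\delta L,l+\delta L]}\le\epsilon U$. The lower bound in Eq. (2.6) therefore gives

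$$D\ge1+[1-o(1)]\frac{z^2}{(1+\epsilon z^2)^2}.$$

Use this for $z\le\epsilon^{-1/3}$. For larger $z$ use $D\ge w_0w_lz^2$, which bounds the remaining integral by $\epsilon^{1/3}/(w_0w_l)\to0$. Hence $\limsup\int_0^\infty dz/D\le\pi/2$. Together with Eq. (B1), this proves Eq. (3.3).
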